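\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{com}{Comment}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\title{On accesses to infinity from some Siegel disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We estimate Siegel disks of unicritical maps uniformly in the order of the critical point, infinite order included. For rotation numbers of bounded type, and for almost every rotation number, the singular value and infinity turn out to be accessible from the exponential Siegel disk, and the dimension of the boundary stays away from $1$ as the order grows.
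\end{abstract}

\section{Introduction}

Let $\theta$ be an irrational number with partial quotients $a_1,a_2,\dots$. Put $\lambda=e^{2\pi i\theta}$ and $f(z)=\lambda(e^z-1)$. We assume throughout that
\begin{equation}\label{arith}
\sup_n\frac1n\sum_{k=1}^n(\log a_k)^2<\infty .
\end{equation}
This holds for every $\theta$ of bounded type and, by the ergodic theorem for the Gauss map, for almost every $\theta$. Such a number is Diophantine, so $f$ has a Siegel disk $\Delta$ around $0$. The map $f=f_\infty$ is the limit of the polynomials
$$f_\ell(z)=\lambda\big((1+z/\ell)^\ell-1\big),\qquad \ell=2,3,\dots$$
Their critical point has order $\ell$ and escapes to infinity, while their critical value is always $-\lambda$, the omitted value of $f$. The question of this note is whether $\Delta$ contains a curve which tends to $-\lambda$, and a curve which tends to $\infty$. We show that it contains both.

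Herman~\cite{he} proved that $\Delta$ is unbounded for Diophantine $\theta$. Herman, Baker and Rippon asked whether the boundary of an unbounded $\Delta$ must contain $-\lambda$. Rippon~\cite{ri} obtained $-\lambda\in\partial\Delta$ for almost every $\theta$. The question was then answered positively by Rempe~\cite{re} and, independently, by Buff and Fagella. These results provide sequences in $\Delta$, but no curves. To our knowledge, neither point was known to be accessible for any $\theta$, the golden mean included.

\begin{com}
(1) Accessibility of $\infty$ is the usual hypothesis in the theory of boundaries of unbounded Fatou components, see~\cite{ki},~\cite{bd},~\cite{bfjk}.

(2) For finite $\ell$ the disk is a quasidisk if $\theta$ has bounded type (Douady, Herman, Shishikura, see~\cite{z1}). It is a Jordan domain for almost every $\theta$, see~\cite{pz},~\cite{z2}. The proofs use surgery, and their bounds depend on the degree.
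\end{com}

Let $\Psi:\DD\to\Delta$ be a conformal isomorphism with $\Psi(0)=0$.

\begin{theo}\label{access}
There are $C,\gamma>0$ and $z_*\in\partial\DD$ such that
$$|\Psi(rz_*)+\lambda|\le C(1-r)^\gamma,\qquad 0\le r<1 .$$
For every $k\ge1$, $\Psi(r\lambda^{-k}z_*)\to\infty$ as $r\to1$.
\end{theo}

\begin{coro}\label{top}
(1) The map $\Psi^{-1}$ extends continuously to the closure of $\Delta$ in $\CC$. In particular, $\partial\Delta$ contains no periodic point.

(2) Both $\partial\Delta$ and the Julia set of $f$ have uncountably many components in $\CC$. The escaping set of $f$ is disconnected.
\end{coro}

We write $HD$ for Hausdorff dimension, and $D(\theta,\ell)$ for the Hausdorff dimension of the boundary of the Siegel disk of $f_\ell$ around $0$. Graczyk and Jones~\cite{gj} proved that $D(\theta,\ell)>1$ when this boundary is a quasicircle through the critical point. This covers bounded type and each finite $\ell$. Our estimate needs no quasicircles and survives as the order grows.

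\begin{theo}\label{dim}
$\displaystyle\inf_{2\le\ell\le\infty}D(\theta,\ell)>1$.
\end{theo}

\begin{com}
We do not know whether these theorems hold for all Diophantine $\theta$, or whether $D(\theta,\ell)\to D(\theta,\infty)$.
\end{com}

The statement of Theorem~\ref{dim} is modeled on a result of Levin and Przytycki~\cite{lp}. Building on~\cite{ls}, they bound from below the dimension of Feigenbaum-like attractors as the order grows. They work with the critical value placed at $0$, so that the maps have a limit of infinite order. The scaling at $0$ stays definite in this limit, and its pull-back to the critical point becomes parabolic. A forward Poincar\'e series which diverges at its critical exponent then gives the lower bound.

Our setting has some similar features: the critical exponent is $2$, and the parabolic motion is a drift to the left in a half-plane. We have no fixed point of renormalization at our disposal. So the definite scaling has to be proved (Corollary~\ref{scal}), and where~\cite{lp} has an iterated function system we use inverse branches chosen scale by scale (Proposition~\ref{shadow}).

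Three ideas are borrowed. The estimate of the Schwarzian derivative of the linearizing map by area is due to Graczyk and \'Swi\c{a}tek~\cite{gs}. Our way of locating the singular orbit is a quantitative form of Fatou's classical argument, close to the shrinking neighborhoods of~\cite{pr}. The probabilistic treatment of Bloch functions is Makarov's~\cite{ma}.

In Sect.~\ref{red} we reduce everything to Theorem~\ref{cover}. The tools are collected in Sect.~\ref{back}, and the proof is given in Sect.~\ref{pf}.

From here on $\theta$ is fixed. The letters $c,C$ denote positive constants which may change from line to line. These constants, and the meaning of ``small'' and ``large'', may depend on $\theta$ but {\it never on $\ell$}. We write $B(w,r)$ for a round disk and $\|x\|$ for the distance from $x$ to $\ZZ$.

\section{Reduction to the critical value}\label{red}
\subsection{Unicritical maps and their limit}
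In the coordinate $w=1+z/\lambda$ the maps $f_\ell$ become
$$H_\ell(w)=\Big(1+\frac{\lambda(w-1)}{\ell}\Big)^\ell,\qquad H_\infty(w)=e^{\lambda(w-1)} .$$
Let $H$ be any one of them. It fixes $1$ with multiplier $\lambda$, and it is a covering over $\CC\setminus\{0\}$. Its only zero, if there is one, is its critical point. Put $v_j=H^j(0)$. The singular values of $H^j$ lie among $v_0,\dots,v_{j-1}$.

Let $\Delta_\ell$ be the Siegel disk of $H_\ell$ around $1$. Since $H$ is an automorphism of $\Delta_\ell$, we have $0\notin\Delta_\ell$. Let $\Phi=\Phi_\ell:\DD\to\Delta_\ell$ be a conformal isomorphism with $\Phi(0)=1$. Then $\Phi(\lambda z)=H(\Phi(z))$.

\subsection{The reduction}
\begin{theo}\label{cover}
There are $C,\gamma,\eta>0$, depending only on $\theta$, such that for all $2\le\ell\le\infty$:

(a) for some $z_\ell\in\partial\DD$ and all $0\le r<1$, $|\Phi_\ell(rz_\ell)|\le C(1-r)^\gamma$;

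(b) $HD(\partial\Delta_\ell)\ge1+\eta$.
\end{theo}

Part (b) is Theorem~\ref{dim}. Part (a), with $\Psi=\lambda(\Phi_\infty-1)$, gives the inequality of Theorem~\ref{access}. Since $e^{\Psi(z)}=\Phi_\infty(\lambda z)$, we get $\re\Psi(r\lambda^{-1}z_*)\to-\infty$. A curve whose image under $f$ tends to $\infty$ tends to $\infty$ itself. This gives the rest of Theorem~\ref{access}.

\begin{proof}[Proof of Corollary~\ref{top}]
Take two points of the dense set $\{\lambda^{-k}z_*\}_{k\ge1}$. The images of the two corresponding radii, together with $\infty$, form a Jordan curve $\Gamma$. Both sides of $\Gamma$ accumulate at $0$, so the two sectors which form $\Delta\setminus\Gamma$ lie on different sides. A finite point of $\partial\Delta$ is not on $\Gamma$, hence it has a neighborhood which meets only one sector. As the two radii are arbitrary, $\Psi^{-1}$ has only one limit value at this point. The extension $\Pi$ satisfies $\Pi\circ f=\lambda\Pi$, and $|\Pi|=1$ on $\partial\Delta$. This proves (1).

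The set $\Pi(\partial\Delta)$ is uncountable, because $\Psi$ has finite radial limits almost everywhere. Two points of $\partial\Delta$ with different images are separated by some $\Gamma$, and $\Gamma\cap\CC$ lies in the Fatou set. Finally, the escaping set is a dense subset of the Julia set~\cite{er},~\cite{el}. This proves (2).
\end{proof}

It remains to prove Theorem~\ref{cover}.

\section{Background on rotations and univalent maps}\label{back}
\subsection{Rotation numbers}
The following is the only deep fact about Siegel disks which we use.

\begin{theo}[Herman~\cite{he}]\label{herman}
Let $\theta$ be Diophantine. If $\ell<\infty$, then $\partial\Delta_\ell$ contains the critical point. The disk $\Delta_\infty$ is unbounded.
\end{theo}

Let $q_k$ be the denominators of the convergents of $\theta$. If $q$ is one of them, then any $q$ consecutive points of an orbit of $x\mapsto x+\theta$ are $1/(2q)$-separated and $2/q$-dense in $\RR/\ZZ$. For $0<t\le1$, let $q(t)$ be the least $q_k\ge1/t$. Given $A\ge2$, call $T\in(0,1]$ {\it $A$-good} if
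$$t\,q(t)\le A\,(T/t)^{1/8}\qquad\mbox{for all }t\le T .$$

\begin{lem}\label{good}
There is $K$ such that, for all $n\ge1$ and $A\ge2$:

(a) $e^{-n}$ is $e^{K\sqrt n}$-good;

(b) the set of $\sigma\in[0,n]$ for which $e^{-\sigma}$ is not $A$-good has measure at most $Kn/\log A$.
\end{lem}
\begin{proof}
Put $l_k=\log(q_k/q_{k-1})\le\log(a_k+1)$. By~(\ref{arith}), $\sum_{j\le k}l_j^2\le Ck$. Also $\log q_k\ge c(k-1)$. If $t=e^{-s}$ and $q_{k-1}<e^s\le q_k$, then
$$\log(tq(t))=\log q_k-s\le l_k\le C\sqrt{1+s}.$$
For $s\ge n$ the last term is at most $K\sqrt n+(s-n)/8$, which is (a).

If $e^{-\sigma}$ is not $A$-good, then $l_k>\log A+(s-\sigma)/8$ for some $s\ge\sigma$ and the corresponding $k$. Hence $l_k>\log A$ and $\sigma\in[\log q_k-9l_k,\log q_k]$. This interval meets $[0,n]$ only if $k\le Cn$. So the measure in (b) is at most $9\sum_{k\le Cn}l_k^2/\log A$.
\end{proof}

\subsection{Univalent maps}\label{univ}
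Koebe's theorems will be used without further mention. If $g$ is univalent in $B(w,\rho)$, then $|g''(w)/g'(w)|\le4/\rho$, and the image contains $B(g(w),\rho|g'(w)|/4)$. If, moreover, $g$ omits $0$, then $|g'(w)/g(w)|\le4/\rho$.

In this subsection $\Phi:\DD\to\CC$ is any univalent map. For $\im\zeta>0$ put
$$\varphi(\zeta)=\Phi(e^{2\pi i\zeta}),\quad N=\frac{\varphi''}{\varphi'},\quad S=N'-\frac{N^2}2,\quad d(\zeta)=\im\zeta\cdot|\varphi'(\zeta)| .$$
Both $N$ and $S$ are holomorphic functions of $e^{2\pi i\zeta}\in\DD$. Their means over every horizontal line are $2\pi i$ and $2\pi^2$ respectively. If $t=\im\zeta\le1/2$, then $\varphi$ is univalent in $B(\zeta,t)$, so
\begin{equation}\label{koebe}
t|N(\zeta)|\le4,\qquad t^2|N'(\zeta)|+t^3|S'(\zeta)|\le C .
\end{equation}
If two such points $\zeta,\zeta'$ are at bounded hyperbolic distance, then $d(\zeta')$ is comparable to $d(\zeta)$, and $|\varphi(\zeta')-\varphi(\zeta)|\le Cd(\zeta)$.

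We need Makarov's inequality (\cite{po}, Theorem 8.9): if $g$ is holomorphic in $\DD$, $g(0)=0$ and $(1-|z|^2)|g'(z)|\le B$, then
\begin{equation}\label{mak}
\int_0^1|g(re^{2\pi ix})|^{2k}dx\le k!\,B^{2k}\Big(\log\frac1{1-r^2}\Big)^k,\qquad k\ge0 .
\end{equation}
It implies that a level curve is seldom close to a fixed shift of itself.

\begin{lem}\label{pinch}
Let $\delta\in\RR\setminus\ZZ$, $0<t\le1/2$ and $Y>0$. The set of $x\in[0,1]$ such that
$$|\varphi(x+\delta+it)-\varphi(x+it)|\le\tfrac12e^{-Y}\|\delta\|\,|\varphi'(x+it)|$$
has measure at most $2\exp(-cY^2/\log(1/t))$.
\end{lem}
\begin{proof}
The function $F(z,w)=\log\frac{\Phi(z)-\Phi(w)}{z-w}$ is holomorphic and symmetric in $\DD^2$, and
$$|\partial_zF|=\Big|\frac{\Phi'(z)}{\Phi(z)-\Phi(w)}-\frac1{z-w}\Big|\le\frac{10}{1-|z|}.$$
For $|w-z|\ge(1-|z|)/2$ this is the one-quarter theorem. For the other $w$ it follows by the maximum principle. Hence $g(z)=F(e^{2\pi i\delta}z,z)-F(z,z)$ satisfies~(\ref{mak}) with $B=80$.

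Put $r=e^{-2\pi t}$. Summing~(\ref{mak}) over $k$, we see that the mean of $\exp(c|g|^2/\log(1/t))$ over $|z|=r$ is at most $2$. Since $|e^{2\pi i\delta}-1|\ge4\|\delta\|$, on the set in question $\re g(re^{2\pi ix})\le-Y$. Apply Chebyshev's inequality.
\end{proof}

Call a scale $T$ {\it $(\kappa,L)$-rough} if every real interval of length $LT$ contains a point $x$ such that $s|N(x+is)|\ge\kappa$ for some $s\in[T/L,T]$.

\begin{theo}\label{rough}
Let $\kappa,\nu>0$ and $L>1$. Suppose that, for all large $n$, the set of $\sigma\in[0,n]$ for which $e^{-\sigma}$ is $(\kappa,L)$-rough has measure at least $\nu n$. Then $HD(\partial\Phi(\DD))\ge1+\eta$, where $\eta>0$ depends only on $\kappa,L,\nu$.
\end{theo}

Criteria of this kind, with roughness at all scales, go back to Jones~\cite{jo} and Rohde~\cite{ro}. The form stated here is proved in the Appendix.

\section{Proof of Theorem~\ref{cover}}\label{pf}
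\subsection{Forward Poincar\'e series and area}
Let $H=H_\ell$, $2\le\ell\le\infty$, with the convention $1/\infty=0$. We use the notation of Sect.~\ref{univ} for $\Phi=\Phi_\ell$, so that $\varphi(\zeta+\theta)=H(\varphi(\zeta))$. Let $h=\log\varphi$ be the branch which vanishes at $i\infty$. Since $\Phi$ omits $0$, for $t\le1/2$ we have
\begin{equation}\label{hb}
t|h'(x+it)|\le4,\qquad |h(\zeta)|\le C\log(1/t)\ \mbox{ if }\im\zeta\ge t .
\end{equation}
The chain rule gives
\begin{align}
N(\zeta+\theta)-N(\zeta)&=(1-\ell^{-1})\,h'(\zeta+\theta),\label{cocN}\\
S(\zeta+\theta)-S(\zeta)&=-\tfrac12(1-\ell^{-2})\,h'(\zeta+\theta)^2.\label{cocS}
\end{align}
The coefficients are bounded away from $0$ and $\infty$. This is what we gain by working at the critical value. Define
$$E(t)=t\int_0^1|h'(x+it)|^2dx,$$
$$b(t)=t\max_x|N(x+it)|,\qquad m(t)=\min_x|\varphi(x+it)| .$$
Note that $\sum_j|h'(\zeta+j\theta)/h'(\zeta)|^2$ is the forward Poincar\'e series of $H$ at $\varphi(\zeta)$, with exponent $2$, in the metric $|dw|/|w|$. By the next lemma $E$ controls its partial sums.

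\begin{lem}\label{area}
Let $t\le T\le1/2$.

(a) If the points $x_j\in\RR/\ZZ$ are $\rho$-separated and $\rho\le t$, then
$$\sum_j|h'(x_j+it)|^2\le CE(t)/(\rho t).$$

(b) $E(t)\le\frac tT\,E(T)\exp\big(10\int_t^Tb(s)\frac{ds}s\big)\le(T/t)^{39}E(T)$.

(c) For small $t$, $E(t)\le C\log(1/t)$ and
$$\int_t^1E(s)\frac{ds}s\le2\pi\log\frac1{m(t)}+C\log\log\frac1t\le C\log\frac1t .$$
\end{lem}
\begin{proof}
By~(\ref{cocN}), $s|h'|\le4b(s)$ on the line $\im\zeta=s$. As $h''/h'=N-h'$, we get $s|h''/h'|\le5b(s)\le20$ there. Integrating horizontally we obtain (a), and integrating vertically we obtain (b).

The integral in (c) is at most the area of $h(\{\im\zeta>t\})$. The exponential is injective on this set, so its vertical sections have length at most $2\pi$. Hence the area is at most $2\pi\log(\bar m/m(t))$, where $\bar m=\max_x|\varphi(x+it)|\ge1$. Now
\begin{equation}\label{inv}
\lambda(\varphi(\zeta)-1)=\ell\big(e^{h(\zeta+\theta)/\ell}-1\big),
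\end{equation}
where for $\ell=\infty$ the right side means $h(\zeta+\theta)$. By~(\ref{hb}), $\bar m\le1+C\log(1/t)\,\bar m^{1/2}$, so $\bar m\le C\log^2(1/t)$. Together with~(\ref{hb}) this gives the displayed inequalities. Finally, $E(t)\le C\int_t^{2t}E(s)\,ds/s$ by (b).
\end{proof}

\subsection{There are no flat scales}
\begin{lem}\label{flat}
There is $\epsilon\in(0,1/40)$ such that, if $T\le\epsilon$ is $A$-good, then $b(T)>\epsilon$ or $E(T)>\epsilon^3/A$.
\end{lem}
\begin{proof}
Let $\im\zeta=t\le1/2$, and let $q\ge1/t$ be one of the $q_k$. By~(\ref{cocS}) and Lemma~\ref{area}(a),
$$|S(\zeta+j\theta)-S(\zeta)|\le CqE(t)/t,\qquad 0\le j<q .$$
These points are $2/q$-dense in the line, and the mean of $S$ is $2\pi^2$. Therefore, by~(\ref{koebe}),
\begin{equation}\label{schw}
t^2|S(\zeta)|\le C\Big(qt\,E(t)+\frac1{qt}+t^2\Big).
\end{equation}

Suppose that $b(T)\le\epsilon$ and $E(T)\le\epsilon^3/A$. Consider those $t\le T$ for which $b\le1/20$ on $[t,T]$, and put $y=t/T$. By Lemma~\ref{area}(b), $E(t)\le\epsilon^3y^{1/2}/A$. Take $q=q(\epsilon ty^{1/8})$. As $T$ is $A$-good,
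$$\epsilon^{-1}y^{-1/8}\le qt\le A\epsilon^{-9/8}y^{-17/64}.$$
So~(\ref{schw}) gives $t^2|S|\le C_0\epsilon y^{1/8}$, with $C_0$ independent of $\epsilon$ and $A$.

Fix $x$, write $y=e^{-\sigma}$, and put $\beta(\sigma)=t|N(x+it)|$. From $N'=S+N^2/2$ we get, almost everywhere,
$$\beta'\le-\beta+\beta^2/2+C_0\epsilon e^{-\sigma/8}\le-\beta/2+C_0\epsilon e^{-\sigma/8}.$$
Hence $b(t)\le(1+3C_0)\epsilon y^{1/8}$. Choose $\epsilon$ with $(1+3C_0)\epsilon<1/40$. By continuity, the bound for $b(t)$ then holds for all $t\le T$.

Thus $\int_0^Tb(t)\,dt/t<\infty$, and $\log|\varphi'|$ is bounded in the strip $0<\im\zeta\le T$. It follows that $\Delta_\ell$ is bounded. It also follows that $|H'(\varphi(\zeta))|=|\varphi'(\zeta+\theta)/\varphi'(\zeta)|$ is bounded below in the strip, so $\partial\Delta_\ell$ contains no critical point. This contradicts Theorem~\ref{herman}.
\end{proof}

From now on $A\ge A_0$, where $A_0$ is a large constant. Call $T$ {\it $A$-regular} if $T\le\epsilon$, $T$ is $A$-good, and $E(T)\le A$. By Lemmas~\ref{good}(b) and~\ref{area}(c), for each $A$ and all large $n$,
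\begin{equation}\label{most}
\big|\{\sigma\in[0,n]:e^{-\sigma}\mbox{ is not $A$-regular}\}\big|\le Cn/\log A .
\end{equation}

\subsection{Inverse branches and the singular orbit}
Let $\psi_j$ be the inverse of $H^j:\Delta_\ell\to\Delta_\ell$. Suppose a germ of $\psi_j$ extends holomorphically to a domain. Then so does the germ of $\psi_k=H^{j-k}\circ\psi_j$ for each $k\le j$. All these extensions are univalent, because $H^k\circ\psi_k={\rm id}$.

\begin{lem}\label{obst}
Let $T$ be $A$-regular. Put $t=T/A^3$, $M=A^4$ and $q=q(t/M)$. Then $q\le A^6/t$, and for no $\zeta$ with $\im\zeta=t$ does the germ of $\psi_q$ at $\varphi(\zeta)$ extend to $B(\varphi(\zeta),Md(\zeta))$.
\end{lem}
\begin{proof}
The bound for $q$ holds since $qt/M\le A\cdot A^{7/8}$. Suppose the germ extends. From $\varphi(\zeta-j\theta)=\psi_j(\varphi(\zeta))$ we get
$$|N(\zeta-j\theta)-N(\zeta)|\le4/(Mt),\qquad0\le j\le q .$$
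These points are $2/q$-dense, and the mean of $N$ is $2\pi i$. By~(\ref{koebe}), on the whole line
$$|N|\le2\pi+\frac8{Mt}+\frac C{qt^2}\le2\pi+\frac C{AT}\le\frac1T .$$
By the maximum principle, $b(s)\le s/T$ for all $s\ge t$. Thus $b(t)\le A^{-3}$ and, by Lemma~\ref{area}(b), $E(t)\le e^{10}A^{-2}$. But $t$ is $A^{11/8}$-good. For large $A_0$ this contradicts Lemma~\ref{flat}.
\end{proof}

So the singular orbit obstructs the inverse branches near every point of the level curve. We now find, by counting, an obstruction which comes late and has space around it.

\begin{prop}\label{shadow}
There is $C_1$ with the following property. Let $T$ be $A$-regular and $t=T/A^3$. Then there are a point $\omega$ with $\im\omega=t$ and an integer $p\ge A^{-C_1}/t$ such that:

(a) $|\varphi(\omega+j\theta)-v_j|\le A^{C_1}d(\omega+j\theta)$ for $0\le j<p$;

(b) for $1\le j<p$, the map $H^j$ is univalent and omits $0$ in $B(0,r)$, where $r=A^{-C_1}|\varphi(\omega)|$.
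\end{prop}
\begin{proof}
Let $M,q$ be as in Lemma~\ref{obst}, and let $Q=\lfloor1/t\rfloor$. For $0\le k<Q$ put
$$\zeta_k=k/Q+it,\qquad w_k=\varphi(\zeta_k),\qquad d_k=d(\zeta_k).$$
The disks $B(w_k,d_k/8)$ are pairwise disjoint. Let $\rho_{n,k}$ be the largest $\rho\le2M$ such that the germ of $\psi_n$ at $w_k$ extends to $B(w_k,\rho d_k)$. Put $\delta_{n,k}=\rho_{n,k}-\rho_{n+1,k}\ge0$. Since $\rho_{0,k}=2M$ and $\rho_{q,k}\le M$,
\begin{equation}\label{total}
\sum_{n<q}\ \sum_{k<Q}\delta_{n,k}\ge QM .
\end{equation}

Call a pair $(n,k)$, $n<q$, {\it active} if $\delta_{n,k}>0$. The germ of $\psi_{n+1}$ extends to any disk around $w_k$ in which $\psi_n$ is defined and has no zero. So, for an active pair, the univalent map $\psi_n$ has a zero within distance $\rho_{n+1,k}d_k$ of $w_k$. This zero is $H^n(0)=v_n$. Let $R_n\le\infty$ be the radius of the largest disk around $v_n$ which carries a branch of $H^{-n}$ sending $v_n$ to $0$. This number does not depend on $k$. For an active pair,
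$$|w_k-v_n|\le2Md_k,\qquad\delta_{n,k}\le R_n/d_k .$$
Call an active pair {\it wide} if $R_n\ge A^{-11}d_k$.

{\it There are many wide pairs.} Fix $n$. By comparison of areas, for any $s>0$ at most $CM^2$ active pairs $(n,k)$ have $s<d_k\le2s$. Summing over $s=2^jA^{11}R_n$, $j\ge0$, we see that the pairs $(n,k)$ which are not wide contribute at most $CM^2A^{-11}$ to~(\ref{total}). The sum over all $n<q$ is at most $CA^3/t\le QM/2$. As $\delta_{n,k}\le2M$, there are at least $Q/4$ wide pairs.

{\it A wide pair gives (a) and (b).} For such a pair $\psi_n$ extends to
$$U=B(w_k,\rho_{n,k}d_k)\cup B(v_n,A^{-11}d_k),$$
since the two branches agree near $v_n$ and the intersection of the disks is connected. A point of the segment $[w_k,v_n]$ at distance $s$ from $v_n$ is at distance at least $\max(s,A^{-11}d_k/2)$ from $\partial U$. Integrating the bound for $\psi_j''/\psi_j'$, we find that $|\psi_j'|$ varies along the segment by a factor of at most $A^C$, for every $j\le n$.

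Put $\omega=\zeta_k-n\theta$ and $p=n+1$. For $0\le j\le n$,
$$\psi_{n-j}(w_k)=\varphi(\omega+j\theta),\quad\psi_{n-j}(v_n)=v_j,\quad|\psi_{n-j}'(w_k)|\,d_k=d(\omega+j\theta).$$
This gives (a). In particular, $|\varphi(\omega)|\le A^Cd(\omega)$. Further, $\psi_n(U)$ contains $B(0,A^{-C}d(\omega))$. The maps $H^j$, $1\le j\le n$, are univalent in $\psi_n(U)$. They omit $0$ there, because every zero of $H^j$ is a critical point. This gives (b).

{\it Some wide pair has large $n$.} We have just seen that $t|h'(\zeta_k-n\theta)|\ge A^{-C}$ for a wide pair. For fixed $n$ these points are $t$-separated. By Lemma~\ref{area}(a)--(b), there are at most $A^C$ wide pairs with a given $n$. Hence one of the wide pairs has $n+1\ge A^{-C}Q/4$.
\end{proof}

\subsection{Scaling at the critical value}
\begin{coro}\label{scal}
(1) There is $\gamma_0>0$ such that $m(t)\le t^{\gamma_0}$ for all small $t$.

(2) If $p\ge2$ in Proposition~\ref{shadow}, then $r\le Cm(1/p)$, and $|v_j|\ge r/64$ for $1\le j<p$.
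\end{coro}
\begin{proof}
(1) Fix $A$ so that the right side of~(\ref{most}) is at most $n/2$. If $T$ is $A$-regular, then Proposition~\ref{shadow}(a) with $j=0$ gives $t|h'(\omega)|\ge A^{-C_1}$. So $E(T/A^3)\ge c$, by Lemma~\ref{area}(a). Consequently $\int_t^1E(s)\,ds/s\ge c\log(1/t)$ for all small $t$. Now apply Lemma~\ref{area}(c).

(2) Take $\alpha$ with $\im\alpha=1/p$ and $|\varphi(\alpha)|=m(1/p)$. We may assume that $|\varphi(\alpha)|<r/2$. By Dirichlet's theorem, $\|j\theta\|\le1/p$ for some $1\le j<p$. By~(\ref{koebe}) and~(\ref{hb}),
$$|(H^j)'(\varphi(\alpha))|=\Big|\frac{\varphi'(\alpha+j\theta)}{\varphi'(\alpha)}\Big|\ge c,\qquad|H^j(\varphi(\alpha))|\le Cm(1/p).$$
Since $H^j$ is univalent and omits $0$ in $B(\varphi(\alpha),r/2)$, we get $r\le Cm(1/p)$.

Next, for any $1\le j<p$ we have $|H^j|\le16|v_j|$ in $B(0,r/2)$. If $|v_j|<r/64$, this disk is mapped into $B(0,r/4)$, so it lies in the basin of an attracting cycle. This is impossible, because by (1) it meets $\Delta_\ell$.
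\end{proof}

\subsection{The access}
We prove Theorem~\ref{cover}(a). Let $n$ be a large integer and $A_n=e^{K\sqrt n}$. By Lemmas~\ref{good}(a) and~\ref{area}(c), $e^{-n}$ is $A_n$-regular. Proposition~\ref{shadow} gives
$$\omega_n=x_n+it_n,\qquad t_n=e^{-n}A_n^{-3},\qquad p_n\ge e^{n-C\sqrt n}.$$
By Corollary~\ref{scal},
\begin{equation}\label{deep}
|\varphi(\omega_n)|\le e^{-\gamma_0n+C\sqrt n}.
\end{equation}
We have to show that the points $\omega_n$ stay near a single vertical line. The reason is that all of them follow the same orbit $v_j$.

\begin{lem}\label{chain}
$\|x_{n+1}-x_n\|\le\exp(-n+Cn^{3/4})$.
\end{lem}
\begin{proof}
Put $\zeta=\omega_n$, $\zeta'=x_{n+1}+it_n$ and $p=\min(p_n,p_{n+1},\lfloor e^n\rfloor)$. The hyperbolic distance from $\zeta'$ to $\omega_{n+1}$ is bounded. So Proposition~\ref{shadow}(a), used twice, gives for $0\le j<p$
$$|\varphi(\zeta'+j\theta)-\varphi(\zeta+j\theta)|\le e^{C\sqrt n}\max\{d(\zeta+j\theta),d(\zeta'+j\theta)\}.$$
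Exchanging $\zeta$ and $\zeta'$ if necessary, we may assume that the maximum is $d(\zeta+j\theta)$ for at least half of these $j$. Put $\delta=\zeta'-\zeta$. We may also assume that $\delta\notin\ZZ$. For such $j$, and for $x$ within $t_n$ of $\re\zeta+j\theta$, we obtain
\begin{equation}\label{close}
|\varphi(x+\delta+it_n)-\varphi(x+it_n)|\le e^{C\sqrt n}\,t_n|\varphi'(x+it_n)| .
\end{equation}
Since $p\le q(e^{-n})\le A_ne^n$, the points $j\theta$, $0\le j<p$, are $2t_n$-separated. Hence~(\ref{close}) holds on a subset of $\RR/\ZZ$ of measure at least $pt_n\ge e^{-C\sqrt n}$.

Define $Y$ by $\frac12e^{-Y}\|\delta\|=e^{C\sqrt n}t_n$, with the constant of~(\ref{close}). By Lemma~\ref{pinch}, either $Y\le0$ or $Y^2/n\le C\sqrt n$. In both cases $Y\le Cn^{3/4}$.
\end{proof}

Thus $x_n$ converges in $\RR/\ZZ$ to a point $x_*$, and
$$\|x_n-x_*\|\le s_n:=\exp(-n+Cn^{3/4}).$$
Let $e^{-n-1}\le t\le e^{-n}$. Join $\omega_n$ to $x_*+it$ by going up to the height $s_n$, then across, then down. By~(\ref{hb}), $h$ changes along this path by at most $Cn^{3/4}$. With~(\ref{deep}) we get $|\varphi(x_*+it)|\le t^{\gamma_0/2}$ for all small $t$. For the remaining $t$, $|\varphi|\le C$ by~(\ref{hb}). This proves (a), with $z_\ell=e^{2\pi ix_*}$ and $\gamma=\gamma_0/2$.

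\subsection{Hausdorff dimension of the boundary}
Theorem~\ref{cover}(b) follows from Theorem~\ref{rough} and the next lemma.

\begin{lem}
The map $\Phi_\ell$ satisfies the hypothesis of Theorem~\ref{rough}, with $\kappa,L,\nu$ independent of $\ell$.
\end{lem}
\begin{proof}
We choose a large $A$ and then a large $P$. Given $\sigma\ge0$, write
$$T=e^{-\sigma},\qquad t=T/A^3,\qquad T'=A^{C_1+1}t,\qquad X(\sigma)=-\log m(t).$$
The function $X$ is non-decreasing and $4$-Lipschitz. By Corollary~\ref{scal}(1), for large $n$,
$$\int_0^n\big(X(\sigma+P)-X(\sigma)\big)\,d\sigma\ge P(\gamma_0n-X(P)).$$
Hence, for large $n$,
\begin{equation}\label{steep}
X(\sigma+P)-X(\sigma)\ge\gamma_0P/2
\end{equation}
on a subset of $[0,n]$ of measure at least $\gamma_0n/10$. By~(\ref{most}) and Lemma~\ref{good}(b), we can fix $A$, independently of $P$, so that for all large $n$ the following holds on a subset of measure at least $\gamma_0n/20$: the inequality~(\ref{steep}) is true, $T$ is $A$-regular, and $T'$ is $A$-good. We show that $T$ is rough for every large $\sigma$ of this kind.

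Take $p$ and $r$ from Proposition~\ref{shadow}, and note that $r\ge A^{-C_1}m(t)$. Start at a point of height $te^{-P}$ where $|\varphi|$ is minimal, and go up until $|\varphi|$ first equals $e^{-\gamma_0P/4}m(t)$. This happens below the height $t$. By~(\ref{steep}), $\log|\varphi|$ gains at least $\gamma_0P/4$ on the way. So we pass a point $\alpha$, of height $s\in[te^{-P},t]$, with
$$s|h'(\alpha)|\ge\gamma_0/4,\qquad\rho:=|\varphi(\alpha)|\le e^{-\gamma_0P/4}A^{C_1}r .$$
Put $\Lambda=\log(r/(64\rho))$. It is as large as we wish if $P$ is large.

For $0\le j<p$ the map $H^j$ is univalent in $B(0,r)$, and $|\varphi'(\alpha)|\le4\rho/s$. Therefore
\begin{equation}\label{fw}
s|N(\alpha+j\theta)-N(\alpha)|\le32\rho/r\le e^{-\Lambda}.
\end{equation}

Now we pull back to the critical point. The set $V=H^{-1}(B(0,r/64))$ is a disk, or a half-plane if $\ell=\infty$. By Corollary~\ref{scal}(2) it contains none of $v_0,\dots,v_{p-2}$. So the germs of $\psi_j$, $j<p$, at $\varphi(\alpha-\theta)$ extend univalently to $V$. The distance from this point to $\partial V$ is $\ell\rho^{1/\ell}(e^{\Lambda/\ell}-1)$, or $\Lambda$ if $\ell=\infty$. In both cases it is at least $\rho^{1/\ell}\Lambda$. By~(\ref{inv}), $|\varphi'(\alpha-\theta)|=\rho^{1/\ell}|h'(\alpha)|\le4\rho^{1/\ell}/s$. Therefore
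\begin{equation}\label{bw}
s|N(\alpha-\theta-j\theta)-N(\alpha-\theta)|\le16/\Lambda,\qquad0\le j<p .
\end{equation}

By~(\ref{cocN}), one of $s|N(\alpha)|$ and $s|N(\alpha-\theta)|$ is at least $\gamma_0/16$. Fix $P$ so that the right sides of~(\ref{fw}) and~(\ref{bw}) are at most $\kappa:=\gamma_0/32$. Then $s|N|\ge\kappa$ at $p$ consecutive points of the orbit of $\alpha$. As $T'$ is $A$-good, $q(T')\le A/T'\le p$, so these points are $2T'$-dense. Thus $T$ is $(\kappa,L)$-rough with $L=\max(5A^{C_1+1},A^3e^P)$. We may take $\nu=\gamma_0/30$.
\end{proof}

\section{Appendix: proof of Theorem~\ref{rough}}
We use the dyadic martingale of~\cite{ma}. Here the constants $c,C$ are absolute.

{\bf 1.} Let $g(\zeta)=\log(\Phi'(e^{2\pi i\zeta})/\Phi'(0))$, with $g(i\infty)=0$. Then $g'=N-2\pi i$ and $\im\zeta\cdot|g'(\zeta)|\le4$. So $g$ has a bounded periodic primitive $G$, which is continuous up to $\RR$. Put $Z=\re G$ on $\RR$. For an interval $I=[x,y]$ let
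$$u_I=\frac{Z(y)-Z(x)}{y-x},\qquad\zeta_I=\frac{x+y}2+i|I| .$$
Integrating $g$ along the other three sides of the square over $I$, we get
\begin{equation}\label{mart}
|u_I-\re g(\zeta_I)|\le C .
\end{equation}
If $I^\pm$ are the halves of a dyadic interval $I$, then $u_{I^\pm}=u_I\pm\xi_I$. By~(\ref{mart}), $|\xi_I|\le B$ for an absolute constant $B\ge1$.

{\bf 2. Claim.} {\it There are $L_1,k,\kappa_1$, depending only on $\kappa$ and $L$, with the following property. Let $T$ be small and $(\kappa,L)$-rough, and let $I$ be dyadic with $L_1T\le|I|<2L_1T$. Then $|\xi_J|\ge\kappa_1$ for some dyadic $J\subset I$ with $|J|\ge2^{-k}|I|$.}

Indeed, let $L_1\ge2L$. There is $\zeta=x+is$, with $x$ in the middle half of $I$ and $T/L\le s\le T$, such that $s|g'(\zeta)|\ge\kappa/2$. Subtract from $Z$ the affine function which agrees with it at the ends of $I$, and call the result $Z_0$. Differentiating the Schwarz integral twice, we get
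$$|g'(\zeta)|\le\int_\RR\frac{|Z_0(y)|}{|y-\zeta|^3}\,dy .$$
Outside $I$, (\ref{mart}) gives $|Z_0(y)|\le C|y-x|\log(8|y-x|/|I|)$. On $I$, the function $Z_0$ is the sum of tent functions of heights $|\xi_J||J|/2$ over all dyadic $J\subset I$. If the Claim fails, then $|Z_0|\le(\kappa_1+B2^{-k})|I|$ on $I$, and so
$$\frac\kappa2\le C\frac s{|I|}+C\frac{|I|}s(\kappa_1+2^{-k})\le\frac C{L_1}+CLL_1(\kappa_1+2^{-k}).$$
This is false if we take $L_1$ large, and then $k$ large and $\kappa_1$ small.

{\bf 3.} The Claim applies to all intervals in a set of dyadic generations of lower density at least $\nu$. Choose a subset of these generations, more than $k$ apart, of lower density at least $\nu/(k+1)$.

Put $\tau=1/(4B^2)$, and define a probability measure $\mu$ on $[0,1)$ by
$$\mu(I^\pm)=\tfrac12(1\pm\tau\xi_I)\,\mu(I).$$
Let $I_n=I_n(x)$ be the dyadic interval of length $2^{-n}$ which contains $x$, and let $V_n=\sum_{j<n}\xi_{I_j}^2$. Given $I_n$, the mean of $u_{I_{n+1}}-u_{I_n}$ is $\tau\xi_{I_n}^2$, and the mean of $\log(2\mu(I_{n+1})/\mu(I_n))$ is at most $\tau^2\xi_{I_n}^2$. Also, $\mu(J)\ge4^{-k}\mu(I)$ in the Claim. Apply the strong law of large numbers for bounded martingale differences, and use~(\ref{mart}). Writing $d_n=d(\zeta_{I_n})$, we obtain for $\mu$-almost every $x$
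\begin{align*}
\log d_n&=-n\log2+\tau V_n+o(n),\\
\log\mu(I_n)&\le-n\log2+\tau^2V_n+o(n),\\
V_n&\ge c_0n-o(n),\qquad c_0=\kappa_1^2\,4^{-k}\nu/(k+1).
\end{align*}
By Egorov's theorem these estimates are uniform on a set $W$ with $\mu(W)>0$.

{\bf 4.} Let $x\in W$ and $\eta=\tau c_0/2$. For large $n$ we have $d_n\ge e^{-n}$, and hence $\mu(I_n)\le d_n^{1+\eta}$. The sequence $-n\log2+\tau V_n$ decreases by at least $\log2-1/4$ at each step. So $\varphi$ has a finite vertical limit $\varphi(x)\in\partial\Phi(\DD)$, and
$$|\varphi(x)-\varphi(\zeta_{I_n})|\le C\sum_{j\ge n}d_j\le d_ne^{o(n)}.$$

Consider a disk of small radius $\rho$. For every $x\in W$ with $\varphi(x)$ in this disk, take the first $I_n(x)$ with $d_n\le\rho$. Then $d_n\ge c\rho$, $n\le C\log(1/\rho)$ and $\mu(I_n)\le\rho^{1+\eta}$. Distinct intervals obtained in this way are disjoint, so the corresponding disks $B(\varphi(\zeta_{I_n}),d_n/8)$ are disjoint too. These disks lie within distance $\rho^{1-o(1)}$ of the given one. Hence there are at most $\rho^{-o(1)}$ of them.

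Thus the image of $\mu|_W$ under $\varphi$ gives mass at most $\rho^{1+\eta-o(1)}$ to every disk of radius $\rho$. By the mass distribution principle, $HD(\partial\Phi(\DD))\ge1+\eta$.\qed

\begin{thebibliography}{99}
\bibitem{bd} I.~N. Baker, P. Dom\'{\i}nguez, Boundaries of unbounded Fatou components of entire functions, Ann. Acad. Sci. Fenn. Math. 24 (1999).
\bibitem{bfjk} K. Bara\'nski, N. Fagella, X. Jarque, B. Karpi\'nska, Accesses to infinity from Fatou components, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{er} A. Eremenko, On the iteration of entire functions, Banach Center Publ. 23 (1989).
\bibitem{el} A. Eremenko, M. Lyubich, Dynamical properties of some classes of entire functions, Ann. Inst. Fourier 42 (1992).
\bibitem{gj} J. Graczyk, P. Jones, Dimension of the boundary of quasiconformal Siegel disks, Invent. Math. 148 (2002).
\bibitem{gs} J. Graczyk, G. \'Swi\c{a}tek, Siegel disks with critical points in their boundaries, Duke Math. J. 119 (2003).
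\bibitem{he} M. Herman, Are there critical points on the boundaries of singular domains?, Comm. Math. Phys. 99 (1985).
\bibitem{jo} P. Jones, Square functions, Cauchy integrals, analytic capacity, and harmonic measure, Lecture Notes in Math. 1384, Springer, 1989.
\bibitem{ki} M. Kisaka, On the connectivity of Julia sets of transcendental entire functions, Ergodic Theory Dynam. Systems 18 (1998).
\bibitem{lp} G. Levin, F. Przytycki, On Hausdorff dimension of some Cantor attractors, arXiv preprint, September 2003.
\bibitem{ls} G. Levin, G. \'Swi\c{a}tek, Dynamics and universality of unimodal mappings with infinite criticality, Comm. Math. Phys. 258 (2005).
\bibitem{ma} N.~G. Makarov, Probability methods in the theory of conformal mappings, Leningrad Math. J. 1 (1990).
\bibitem{pz} C.~L. Petersen, S. Zakeri, On the Julia set of a typical quadratic polynomial with a Siegel disk, Ann. of Math. 159 (2004).
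\bibitem{po} Ch. Pommerenke, Boundary Behaviour of Conformal Maps, Springer, 1992.
\bibitem{pr} F. Przytycki, Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures, Trans. Amer. Math. Soc. 350 (1998).
\bibitem{re} L. Rempe, On a question of Herman, Baker and Rippon concerning Siegel disks, Bull. London Math. Soc. 36 (2004).
\bibitem{ri} P.~J. Rippon, On the boundaries of certain Siegel discs, C. R. Acad. Sci. Paris 319 (1994).
\bibitem{ro} S. Rohde, On conformal welding and quasicircles, Michigan Math. J. 38 (1991).
\bibitem{z1} G. Zhang, All bounded type Siegel disks of rational maps are quasi-disks, Invent. Math. 185 (2011).
\bibitem{z2} G. Zhang, Polynomial Siegel disks are typically Jordan domains, arXiv:1208.1881.
\end{thebibliography}
\end{document}
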